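# The acyclic edge-colouring conjecture holds asymptotically, even for lists

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of maximum degree $\Delta$ has a proper edge colouring with $\Delta+O(\Delta/\log\Delta)$ colours and no two-coloured cycle. The same holds for colouring from arbitrary lists. The proof adapts the retrospective analysis that Kwan, Sah, Sawhney and Simkin used to construct high-girth Steiner triple systems.

## 1. Introduction

Graphs are finite and simple, and logarithms are natural. A proper edge colouring is *acyclic* if no cycle is two-coloured. Let $a'(G)$ be the least number of colours in an acyclic edge colouring of $G$. Fiamčík (1978) and Alon, Sudakov and Zaks (2001) conjectured that $a'(G)\le\Delta+2$. To my knowledge, even the asymptotic form $a'(G)\le(1+o(1))\Delta$ has remained open.

### Previous results

The following account is from memory. The general bounds have the form $a'(G)\le C\Delta+O(1)$.

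| $C$ | Authors |
|---|---|
| 64 | Alon, McDiarmid and Reed (1991) |
| 16 | Molloy and Reed (1998) |
| 9.62 | Ndreca, Procacci and Scoppola (2012) |
| 4, also for lists | Esperet and Parreau (2013) |
| 3.74 | Giotis, Kirousis, Psaromiligkos and Thilikos (2017) |
| 3.569 | Fialho, de Lima and Procacci (2020) |

I also recall preprints by Kirousis, Livieratos and coauthors announcing $C\approx3.14$ and $C=2$, whose status I cannot check.

Cai, Perarnau, Reed and Watts (2017) obtained $(1+\varepsilon)\Delta$ for large $\Delta$ when the girth is large in terms of $\varepsilon$. The conflict-free matching theorems of Delcourt and Postle, and of Glock, Joos, Kim, Kühn and Lichev, treat forbidden configurations of bounded size, so they address only cycles of bounded length.

### The new result

**Theorem 1.** *Let $\Delta$ be sufficiently large, and let $G$ have maximum degree at most $\Delta$. Suppose every edge has a list of at least*
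$$\Delta+4\cdot10^5\,\frac{\Delta}{\log\Delta}$$
*colours. Then $G$ has a proper edge colouring from these lists in which the union of any two colour classes is a disjoint union of paths, each with fewer than $200\lceil\log^2\Delta\rceil$ edges.*

This gives the optimal leading constant $1$, with no assumption on the girth or order of $G$. It also strengthens Kahn's theorem that the list chromatic index is $(1+o(1))\Delta$. The exact bound $\Delta+2$ is not proved here.

### Method and credit

Regard an edge $uv$ of colour $c$ as a triple $\{u,v,c\}$. A two-coloured $k$-cycle consists of $k$ triples on $k+2$ points. Such configurations are what Kwan, Sah, Sawhney and Simkin exclude in *High-girth Steiner triple systems*.

We use their **retrospective analysis** (their Sections 3.1 and 9). One proves a product bound for the probability that prescribed triples were chosen. One then recovers statistics of the process from planted weights and high moments. This idea builds on work of Bohman and Warnke and on the Rödl–Ruciński deletion method. We also use equalising coin flips, as in the colouring arguments of Kahn and of Molloy and Reed.

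Our setting needs three additions.

1. Cycles have unbounded length, so the product bound must not lose a constant factor per triple (Lemma 4).
2. Planted weights must not grow exponentially with the length. We bound them by walks in which each step has total weight at most $1$ (Section 5).
3. The graph may be arbitrarily large compared with $\Delta$. Our process discards triples with atypical surroundings. This makes the product bound unconditional and lets us apply the local lemma to the whole process at once.

### Standard tools

* **Vizing's theorem.** The edges of $G$ can be partitioned into $\Delta+1$ matchings.
* **Bernstein's inequality.** If $X$ is a sum of independent variables with values in $[0,b]$, then $\Pr(X\ge \mathbb EX+t)\le\exp\big(-t^2/(2b(\mathbb EX+t))\big)$.
* **The local lemma.** Consider finitely many events determined by independent variables. Write $B\sim B'$ if two distinct events share a variable. If numbers $x_B\in[0,1)$ satisfy $\Pr(B)\le x_B\prod_{B'\sim B}(1-x_{B'})$ for all $B$, then with positive probability no event occurs. The same conclusion holds if each event has probability at most $q$ and at most $D\ge1$ neighbours, where $4qD\le1$.

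## 2. Notation

All implicit constants are absolute. Set
$$\varepsilon=\frac{10^5}{\log\Delta},\quad L=\lceil\log^2\Delta\rceil,\quad T=\lceil\Delta^{0.01}\rceil,\quad s=\lceil\Delta^{0.02}\rceil,\quad N=\Delta^{0.03},\quad m=\Delta^{1/2},$$
$$d=\Big\lceil\frac{\Delta+1}{T}\Big\rceil,\qquad p=\frac{1-2\varepsilon}{Td},\qquad K=\Big\lceil\frac{1+\varepsilon}{p}\Big\rceil,\qquad\theta=\frac{1-\varepsilon}{T}.$$
For large $\Delta$,
$$K\le(1+4\varepsilon)\Delta,\quad \Delta p\le1-\varepsilon,\quad Kp\le2,\quad(1+\varepsilon)dp\le\theta\le\frac1T,\quad4Ls\le N.\tag{1}$$
Shrink every list to size $K$. By Vizing's theorem, partition $E(G)$ into *classes* $E_1,\dots,E_T$, each of maximum degree at most $d$.

Put $r_i=1-i\theta$, so that $r_0=1$ and $r_T=\varepsilon$. Put $a_0=1$, and for $1\le i\le T$ define
$$\alpha_i=\log\frac{r_{i-1}}{r_i},\qquad h_i=2\alpha_i+\frac{20\theta}{r_{i-1}^2},\qquad a_i=\exp(-h_1-\dots-h_i).$$
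We have $\theta/r_{i-1}\le\alpha_i\le\theta/r_i$ and $\sum_i\theta/r_{i-1}^2\le\sum_i(1/r_i-1/r_{i-1})\le1/\varepsilon$. Hence
$$h_i\le\frac{22}{\varepsilon^2T},\qquad \sum_i h_i^2=o(\varepsilon),\qquad a_i\ge\varepsilon^2\exp(-20/\varepsilon)\ge\Delta^{-0.001}.\tag{2}$$

An *atom* is a pair $x=(uv,c)$, where $c$ is in the list of the edge $uv$. Its class is that of $uv$, and its two *ports* are $(u,c)$ and $(v,c)$. Let $R(\rho)$ be the set of atoms using the port $\rho$. A set of atoms is *proper* if no two share a port. For a set $U$ of atoms, define
$$\operatorname{rep}(U)=2|U|-\#\{\text{ports used by }U\}.$$
This quantity is nondecreasing under inclusion and vanishes on proper sets.

An *alternating* path or cycle is a set of atoms on distinct edges that form a path or cycle, with two distinct colours alternating. A single atom counts as a path. An alternating cycle is *short* if it has at most $2L$ atoms. It is *tied* if two of its atoms have the same class.

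Let $M$ be proper. An atom is *$M$-free* if neither of its ports is used by $M$. For an $M$-free atom $x$, let $\mathcal C_M(x)$ be the set of short alternating cycles $C$ such that $C\setminus M=\{x,y\}$ for some $M$-free $y\ne x$. Let $\Gamma_M(x)$ be the set of these atoms $y$. Note that $y\in\Gamma_M(x)$ if and only if $x\in\Gamma_M(y)$.

The *second colour* of an alternating cycle through $x$ is its colour other than that of $x$.

**Lemma 2.** *Distinct members of $\mathcal C_M(x)$ have distinct second colours.*

*Proof.* Let $x=(uv,c)$, and let $C\in\mathcal C_M(x)$ have second colour $b$, with $C\setminus M=\{x,y\}$. From $u$, follow atoms of $M$ with colours $b,c,b,\dots$ for as long as possible. Since $M$ is proper, this walk follows $C$ until it reaches an end of $y$. It stops there because $y$ is free. The same holds from $v$, so $b$ determines $C$. ∎

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $\exp(-\Omega(\Delta^{0.015}))$. An intersection of $\Delta^{O(L)}$ such events also holds w.o.p. We may therefore take union bounds over all rounds, and over all vertices and atoms within distance $O(L)$ of a given vertex.

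## 3. The random process

There are $T$ rounds. After round $i$ we have a set $P_i$ of atoms *picked* so far and a set $A_i$ of *alive* atoms. Initially $P_0=\emptyset$ and all atoms are alive. Let $M_i$ consist of the atoms of $P_i$ that share no port with another atom of $P_i$.

The rules will ensure that no atom of $A_i$ uses a port of $P_i$. In particular, atoms of $A_i$ are $M_i$-free. An atom may stay alive after its edge has picked a different atom. We use such atoms for recolouring at the end.

In round $i$, write $\Gamma=\Gamma_{M_{i-1}}$, and let $B_i$ be the set of atoms of $A_{i-1}$ in class $i$. Call $x\in A_{i-1}$ *safe* if the following hold.

* **(S1)** $|B_i\cap R(\rho)|\le(1+\varepsilon)da_{i-1}/r_{i-1}$ for both ports $\rho$ of $x$.
* **(S2)** $|B_i\cap\Gamma(x)|\le20da_{i-1}/r_{i-1}^2$.
* **(S3)** $\Gamma(x)$ has at most $m$ atoms on any one edge and at most $m$ atoms using any one port. Also, $|\Gamma(x)\cap\Gamma(x')|\le m$ for every $M_{i-1}$-free $x'\ne x$.

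**Picking.** Each edge of $E_i$ with at least $a_{i-1}/p$ safe atoms picks one of them uniformly and independently. Other edges pick nothing in this round. Let $\pi(y)$ be the probability, given the earlier rounds, that $y$ is picked. Then $\pi(y)\le p/a_{i-1}$. Extend $\pi$ additively to sets.

**Updating.** For a safe atom $x$ with ports $\rho,\rho'$, put
$$Y(x)=B_i\cap\big(R(\rho)\cup R(\rho')\cup\Gamma(x)\big).$$
By (1), (S1) and (S2),
$$\pi(R(\rho)),\ \pi(R(\rho'))\le\alpha_i,\qquad\pi(Y(x))\le h_i.\tag{3}$$
Toss an independent coin for $x$ with heads probability $\exp(\pi(Y(x))-h_i)$. The set $A_i$ consists of the safe atoms $x$ whose coin shows heads and for which no atom of $Y(x)$ was picked.

A pick kills every atom sharing a port with it. Thus two picks can share a port only if they have the same class. It follows that $M_0\subseteq M_1\subseteq\dots\subseteq M_T$. From now on, write
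$$M=M_T,\qquad Q=P_T\setminus M.$$

**Lemma 3.** *Let $C$ be a short alternating cycle. If $C\subseteq M$, or if $C\setminus\{x\}\subseteq M$ for some $x\in C\cap A_T$, then $C$ is tied.*

*Proof.* Suppose $C$ is not tied. In the first case, let $x$ be its atom of largest class. In both cases, let $y$ be the atom of $C\setminus\{x\}$ of largest class, say $i$. Then $x\in A_i$, the atom $y$ is picked in round $i$, and $C\setminus\{x,y\}\subseteq M_{i-1}$. So $y\in Y(x)$ in round $i$, which contradicts $x\in A_i$. ∎

**Locality.** Implement the process using an independent uniform variable for each edge and for each atom–round pair. The status of an atom after a round depends only on the previous state and the new variables within distance $O(L)$. Its entire history therefore depends only on variables within distance $O(LT)$.

## 4. The product bound

**Lemma 4.** *If $0\le i\le T$ and $S,A$ are disjoint sets of atoms with $|S|+|A|\le N$, then*
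$$\Pr(S\subseteq P_i,\ A\subseteq A_i)\le2\,p^{|S|}\,a_i^{|A|}\,r_i^{-\operatorname{rep}(S\cup A)}.$$

*Proof.* We may assume that the atoms of $S$ lie on distinct edges and have classes at most $i$. Let $S_j$ be the part of $S$ in class $j$, and put $U_j=A\cup S_{j+1}\cup\dots\cup S_i$. For every $j\le i$, the event in question implies the event $F_j$ that all of $S_j$ is picked in round $j$ and $U_j\subseteq A_j$.

Condition on the history before round $j$. If an atom of $S_j\cup U_j$ is not safe, then $F_j$ is impossible. Otherwise, put $Y=\bigcup_{x\in U_j}Y(x)$.

Build this union one set at a time. By (3), each repeated use of a port causes an overlap of $\pi$-measure at most $\alpha_j$. There are $\operatorname{rep}(U_j)$ such repetitions. Every other overlap lies in an intersection of one of the forms
$$R(\rho)\cap R(\rho')\ \ (\rho\ne\rho'),\qquad R(\rho)\cap\Gamma(x),\qquad\Gamma(x)\cap\Gamma(x')\ \ (x\ne x').$$
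There are $O(N^2)$ relevant intersections. The first kind has at most one atom, and the others have at most $m$ by (S3).

Let $Y'$ be obtained from $Y$ by removing all atoms on the edges of $S_j$. Each $Y(x)$ has at most $m+1$ atoms on any edge, so this removes $O(N^2m)$ atoms. Consequently,
$$\pi(Y')\ge\sum_{x\in U_j}\pi(Y(x))-\alpha_j\operatorname{rep}(S\cup A)-\eta,\qquad \eta=O(N^2mp/a_T).$$

Edges pick independently, so the probability that no atom of $Y'$ is picked is at most $\exp(-\pi(Y'))$. This event is independent of the coins and of the picks on the edges of $S_j$. Hence
$$\Pr(F_j\mid\text{history})\le\Big(\frac p{a_{j-1}}\Big)^{|S_j|}\exp\big(-h_j|U_j|+\alpha_j\operatorname{rep}(S\cup A)+\eta\big).$$

Multiply over $j\le i$. An atom of $S_j$ contributes $(p/a_{j-1})\exp(-h_1-\dots-h_{j-1})=p$. An atom of $A$ contributes $a_i$. Finally, $\exp(\alpha_1+\dots+\alpha_i)=1/r_i$, and $T\eta=o(1)$ by (2). ∎

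## 5. Planted weights

A *fact* is a statement "$x\in M$", with weight $p$, or "$x\in Q$", with weight $p/\varepsilon^2$. For a set $H$ of facts, let $w(H)$ be the product of their weights. An atom, edge, vertex or colour *occurs* in $H$ if it is, or belongs to, an atom mentioned in $H$.

Call $H$ *consistent* if the atoms it asserts to be in $M$ form a proper set. Every set of true facts is consistent.

An atom of $M$ shares no port with another pick. So if $S\subseteq M$ and $S'\subseteq Q$, then $\operatorname{rep}(S\cup S')\le2|S'|$. Lemma 4 gives
$$\Pr(\text{all facts of }H\text{ are true})\le2w(H)\qquad\text{whenever }|H|\le N.\tag{4}$$

A *witness* is a set of at most $4L$ facts. Families of witnesses are finite and counted with multiplicity. The *$H$-weight* of a family $\mathcal W$ is
$$\sum_{W\in\mathcal W:\ H\cup W\text{ consistent}}w(W\setminus H).$$

**Lemma 5.** *Let $\mu>0$. Suppose that for every consistent $H$ with $|H|\le N$ we have a deterministic family $\mathcal W(H)$ of $H$-weight at most $\mu$. Then w.o.p. there is such an $H$ for which at most $2\mu$ members of $\mathcal W(H)$ are true.*

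*Proof.* Let $Z$ count sequences of true witnesses $W_1,\dots,W_s$ with $W_j\in\mathcal W(H_{j-1})$, where $H_0=\emptyset$ and $H_j=H_{j-1}\cup W_j$. Each $H_j$ has size at most $4Ls\le N$, and
$$w(H_s)=\prod_jw(W_j\setminus H_{j-1}).$$
Apply (4) and sum over $W_s,W_{s-1},\dots,W_1$ in turn. This gives $\mathbb EZ\le2\mu^s$. If the conclusion fails, then $Z\ge(2\mu)^s$. By Markov's inequality, this has probability at most $2^{1-s}$. ∎

### Bounding weights by exploration

Suppose a witness asserts that certain atoms lie in $M$. Reveal these atoms one at a time, adding each revealed fact to $H$. The following bounds for the individual steps multiply.

* **Open step.** One end and the colour of the next atom are known. If an atom already asserted to be in $M$ uses this port, consistency forces that atom, at weight $1$. Otherwise there are at most $\Delta$ choices, of total weight at most $\Delta p\le1-\varepsilon$. In either case the step costs at most $1$.
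* **Closed step.** The edge and colour are known, and the fact is new. The step costs at most $p$.
* **Unknown colour.** A colour required not to occur in $H$ can be chosen when its first atom is revealed, from the list of that atom's edge. This costs one extra factor $K$.

Here is an example that we use twice. Fix an atom $x$. Consider pairs $(C,y)$, where $C$ is a short alternating cycle through $x$ whose second colour does not occur in $H$, and $y\in C\setminus\{x\}$. Then
$$\text{the witnesses “}C\setminus\{x,y\}\subseteq M\text{” have total $H$-weight at most }4L^2K.\tag{5}$$
Indeed, choose the length of $C$ and the position of $y$. Reveal $C\setminus\{x,y\}$ by open steps from the ends of $x$. At least one revealed atom has the second colour, and $y$ is then determined.

## 6. Atoms are safe and lists stay large

**Lemma 6.** *Fix an atom $x=(e,c)$ and $0\le i\le T$. W.o.p., if $x$ is $M_i$-free, then:*

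*(a) every vertex outside $e$ lies on at most $4N$ cycles of $\mathcal C_{M_i}(x)$;*

*(b) $x$ satisfies (S3) with $M_i$ in place of $M_{i-1}$.*

*Proof.* (a) Fix $u\in e$ and a vertex $z\notin e$ within distance $2L$ of $u$. Consider paths from $u$ to $z$ of length at most $2L$, coloured $b,c,b,\dots$ for some $b\ne c$. Let $\mathcal W(H)$ consist of the assertions that such a path lies in $M$, with $b$ not occurring in $H$.

For each length, explore from $z$ and treat the atom at $u$ as a closed step. The total $H$-weight is at most $2LKp\le4L$. At most $N$ colours occur in $H$. So by Lemma 5, w.o.p. at most $N+8L\le2N$ colours $b$ admit such a path in $M$.

Every cycle of $\mathcal C_{M_i}(x)$ through $z$ contains such a path from one of the two ends of $e$. Lemma 2 and a union bound prove (a).

(b) Write $\Gamma=\Gamma_{M_i}$. Every edge other than $e$ has an end outside $e$, so by (a) it carries at most $4N$ atoms of $\Gamma(x)$. The edge $e$ carries none. The bound $4N$ also holds for a port at a vertex outside $e$. A port at an end of $e$ determines the second colour, so at most one atom of $\Gamma(x)$ uses it.

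It remains to bound $|\Gamma(x)\cap\Gamma(x')|$. By a union bound we may fix $x'=(e',c')\ne x$ within distance $O(L)$. Suppose that $x'$ is $M_i$-free.

For each $y$ in the intersection, choose $C\in\mathcal C_{M_i}(x)$ and $C'\in\mathcal C_{M_i}(x')$ through $y$, with second colours $b$ and $b'$. By Lemma 2, each of $b,b'$ determines $y$. Also $\{b,c\}\ne\{b',c'\}$, since otherwise Lemma 2 applied to $y$ gives $C=C'$ and $x=x'$.

Given $H$, call $(y,C,C')$ *fresh* if:

* neither $b$ nor $b'$ occurs in $H$ or belongs to $\{c,c'\}$; and
* no vertex of $C$ outside $e$ occurs in $H$ or belongs to $e'$.

By (a), for any $H$ with $|H|\le N$, only $O(N^2)$ of the chosen triples are not fresh. A fresh triple has one of two types:

* **I.** The colour of $y$ is $c=c'$, and $b\ne b'$.
* **II.** The colour of $y$ is $b=b'$, and $c\ne c'$.

Let $\mathcal W(H)$ be indexed by all potential fresh triples of these types. The witness asserts that $C\setminus\{x,y\}$ and $C'\setminus\{x',y\}$ lie in $M$. By (5), revealing $C$ and $y$ costs at most $4L^2K$. There are then $O(L^2)$ choices for the length of $C'$ and the position and orientation of $y$ in it.

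In type I, $C'\setminus\{x',y\}$ consists of two paths with known ends. Each begins with an atom of colour $b'$, and this colour occurs in neither $H$ nor $C$. Treat these two atoms as closed steps and the others as open steps. The cost is at most $Kp^2$.

In type II, let $z$ be an end of $y$ outside $e$. By freshness, $z\notin e'$ and $z$ does not occur in $H$. The atom of $C'$ at $z$ with colour $c'$ is therefore different from $x'$ and does not occur in $H$. It is not in $C$, because $c'\notin\{b,c\}$. Treat it as a closed step, after revealing the other atoms by open steps from the ends of $x'$. The cost is at most $p$.

The total $H$-weight is $O(L^4(K^2p^2+Kp))=O(L^4)$. By Lemma 5, w.o.p.
$$|\Gamma(x)\cap\Gamma(x')|=O(N^2+L^4)\le m.\qquad∎$$

**Lemma 7.** *Fix an atom $x$ and a round $i$. W.o.p., if $x\in A_{i-1}$, then $x$ is safe in round $i$.*

*Proof.* Lemma 6 gives (S3). Write $a=a_{i-1}$ and $r=r_{i-1}$.

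For (S1), let $X=|B_i\cap R(\rho)|$ and $\mu=da/r\ge\Delta^{0.98}$. At most $d$ atoms of class $i$ use $\rho$, and any $s$ of them have $\operatorname{rep}=s-1$. By Lemma 4,
$$\mathbb E[X(X-1)\cdots(X-s+1)]\le2\mu^s.$$
Since $s\le\varepsilon\mu/2$, we obtain $\Pr(X>(1+\varepsilon)\mu)\le2(1+\varepsilon/2)^{-s}$, as required.

For (S2), write $x=(uv,c)$. Consider pairs $(C,y)$ where $C$ is a short alternating cycle through $x$, the atom $y\in C\setminus\{x\}$ has class $i$, and all atoms of $C\setminus\{x,y\}$ have smaller class. Say that the pair is *present* if $y\in A_{i-1}$ and $C\setminus\{x,y\}\subseteq M_{i-1}$.

The number of pairs with $|C|=k+2$ is at most
$$(k+1)\,K\,d\,((i-1)d)^{k-1}.$$
To see this, choose the position of $y$ and designate one position other than those of $x,y$. Walk towards the designated position from both ends of $x$, which determines its edge. Then choose the second colour.

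Since $(i-1)dp\le1-r$, it follows that
$$\sum_{(C,y)}a\,p^{|C|-2}\le Kp\,da\sum_{k\ge1}2k(1-r)^{k-1}\le\frac{4da}{r^2}=:\nu.$$

Let $Z$ count ordered $s$-tuples of present pairs whose cycles have distinct second colours and are vertex-disjoint outside $\{u,v\}$. For such a tuple, the sets $C\setminus\{x\}$ are disjoint and their union is proper. Lemma 4 gives $\mathbb EZ\le2\nu^s$.

Suppose $x$ is alive, (S2) fails, and Lemma 6(a) holds for $M_{i-1}$. Then more than $5\nu$ cycles of $\mathcal C_{M_{i-1}}(x)$ give present pairs. They have distinct second colours, and each meets at most $8LN$ of these cycles outside $\{u,v\}$. Greedy selection gives
$$Z\ge(5\nu-8sLN)^s\ge(2\nu)^s.$$
This has probability at most $2^{1-s}$. ∎

**Lemma 8.** *For each edge $e$, w.o.p. $e$ picks an atom and carries at least $\Delta^{0.999}$ atoms of $A_T$.*

*Proof.* Let $X_i$ count the atoms of $A_i$ on $e$. Condition on the history before round $i$, and let $S$ be the set of safe atoms on $e$.

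For $f\in E_i$, let $\xi_f$ count the atoms $x\in S$ for which $f$ picks an atom of $Y(x)$. Picks are safe, so (S3) and the symmetry of $\Gamma$ give $\xi_f\le m+1$.

The number of atoms of $S$ that die is at most $\sum_f\xi_f$ plus the number of their coins showing tails. This is a sum of independent variables in $[0,m+1]$, with mean
$$\sum_{x\in S}\Big(\pi(Y(x))+1-\exp\big(\pi(Y(x))-h_i\big)\Big)\le h_i|S|\le K.$$
By Bernstein's inequality, it exceeds its mean by $\Delta^{0.8}$ with probability at most $\exp(-\Omega(\Delta^{0.1}))$.

Together with Lemma 7, this shows that w.o.p., in every round, all alive atoms on $e$ are safe and $X_i\ge(1-h_i)X_{i-1}-\Delta^{0.8}$. Using (2) and $1-h\ge\exp(-h-h^2)$ for $0\le h\le1/2$, we get
$$X_i\ge Ka_i\exp\Big(-\sum_jh_j^2\Big)-T\Delta^{0.8}\ge(1-o(\varepsilon))Ka_i\ge\frac{a_i}p.$$
Thus $e$ picks in its round, and $X_T\ge a_T/p\ge\Delta^{0.999}$. ∎

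## 7. The edges that need recolouring

A *defect rooted at an atom $z$* is a witness of one of the following forms.

* **(D1)** "$z,z'\in Q$", where $z'\ne z$ has the same class as $z$ and shares a port with it.
* **(D2)** "$C\subseteq M$", where $C$ is a tied short alternating cycle through $z$.
* **(D3)** "$P\subseteq M$", where $P$ is an alternating path of $L$ atoms beginning with $z$.

An edge is *defective* if one of its atoms is the root of a true defect. An atom $x$ is *spoiled* if $C\setminus\{x\}\subseteq M$ for some tied short alternating cycle $C$ through $x$. Put
$$\sigma=\Delta^{-0.009},\qquad\Delta_1=\Delta^{0.992}.$$

**Lemma 9.** *Let $H$ be consistent with $|H|\le2N$, and let $f$ be an edge. The defects whose root lies on $f$ and does not occur in $H$ have total $H$-weight at most $\sigma$.*

*Proof.* The fact about the root is always new. There are five cases.

1. *Type (D1).* If "$z'\in Q$" is not in $H$, the total is at most $2Kd(p/\varepsilon^2)^2=O(\varepsilon^{-4}/T)$. Otherwise, $z'$ determines the root, and the total is at most $2Np/\varepsilon^2$.

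2. *Types (D2) and (D3), with both colours occurring in $H$.* Choose the colours, length and direction. The root costs $p$, and the remaining steps are open. The total is $O(LN^2p)$.

3. *Type (D3), with a colour not occurring in $H$.* At least $L/2-1$ open steps after the root reveal new facts. The total is $O((K+N)^2(1-\varepsilon)^{L/2-1})$, which is $O(1/\Delta)$ because $\varepsilon L\ge10^5\log\Delta$.

4. *Type (D2), with exactly one colour occurring in $H$.* The other colour appears on an atom different from the root. Treat that atom and the root as closed steps, and the rest as open steps. The total is $O(LNKp^2)$.

5. *Type (D2), with neither colour occurring in $H$.* Fix the length $k\ge4$ and two positions of equal class. Designate a position different from these two and from $f$, and explore towards it from both ends of $f$. One of the $k-2$ explored edges must lie in an already known class. Thus there are at most $k^2d\Delta^{k-3}$ underlying cycles of length $k$, each with at most $K^2$ colourings. The total is at most
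$$\sum_{4\le k\le2L}k^2K^2d\Delta^{k-3}p^k=O(L^3/T).$$

The sum of these bounds is at most $\Delta^{-0.01+o(1)}\le\sigma$. ∎

**Lemma 10.** *For each fixed vertex $v$, edge $e$ and atom $x$, w.o.p.:*

*(a) at most $\Delta_1$ edges at $v$ are defective;*

*(b) at most $\Delta_1$ atoms on $e$ are spoiled;*

*(c) if $x$ is $M$-free, at most $\Delta_1$ atoms of $\Gamma_M(x)$ lie on defective edges.*

*Proof.* We apply Lemma 5 three times.

(a) Take all defects rooted on edges at $v$ that do not occur in $H$. By Lemma 9, their $H$-weight is at most $\sigma\Delta$. So w.o.p. there are at most $N+2\sigma\Delta\le\Delta_1$ defective edges at $v$.

(b) Take the witnesses "$C\setminus\{z\}\subseteq M$", where $z$ lies on $e$, its colour does not occur in $H$, and $C$ is a tied short alternating cycle through $z$. Adding "$z\in M$" preserves consistency, multiplies the weight by $p$, and gives a defect rooted at $z$. The $H$-weight is therefore at most $\sigma/p$. So w.o.p. at most $N+2\sigma/p\le\Delta_1$ atoms on $e$ are spoiled.

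(c) Take a pair $(C,y)$ as in (5) such that the edge of $y$ does not occur in $H$. Combine "$C\setminus\{x,y\}\subseteq M$" with a defect rooted on that edge. After $C\setminus\{x,y\}$ is revealed, the enlarged set of facts has size at most $2N$ and still does not mention the edge of $y$. By (5) and Lemma 9, the total $H$-weight is at most $4L^2K\sigma$.

By Lemmas 2 and 6(b), the restrictions involving $H$ exclude at most $N+Nm$ atoms of $\Gamma_M(x)$. The required count is thus w.o.p. at most $N+Nm+8L^2K\sigma\le\Delta_1$. ∎

## 8. Proof of Theorem 1

### Fixing a good outcome

For each vertex $v$, consider the event that a conclusion of Lemma 8 or Lemma 10 fails for $v$, for an edge at $v$, or for an atom on such an edge. This event has probability at most $\exp(-\Omega(\Delta^{0.015}))$. By locality, it shares variables with at most
$$\Delta^{O(LT)}=\exp\big(O(\Delta^{0.01}\log^3\Delta)\big)$$
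other such events. By the local lemma, there is an outcome in which these conclusions hold everywhere. Fix it.

Let $M'$ be obtained from $M$ by removing the atoms on defective edges. Every edge made a pick, and a pick in $Q$ makes its edge defective. Hence $M'$ properly colours exactly the non-defective edges.

By (D3), $M'$ contains no alternating path of $L$ atoms. By Lemma 3 and (D2), it contains no short alternating cycle. It therefore contains no alternating cycle at all.

### Completing the colouring

Put $\ell=\lceil\Delta^{0.998}\rceil$. By Lemmas 8 and 10(b), we can select $\ell$ unspoiled atoms of $A_T$ on every defective edge. Call these atoms *candidates*. All candidates are $M$-free.

In what follows, paths and cycles are alternating and consist of candidates and atoms of $M'$. A cycle with $k\ge1$ candidates has at most $kL$ atoms. The case $k=1$ is impossible, since by Lemma 3 its candidate would be spoiled.

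Call the following sets of candidates *bad*:

1. two candidates sharing a port;
2. the set of candidates on a cycle;
3. the set of candidates on a path that begins and ends with a candidate and contains exactly $200$ candidates.

We count the bad sets containing a fixed candidate $x$.

By Lemma 10(a), at most $2\Delta_1$ are of the first kind. A cycle with two candidates is short, so by Lemma 10(c) such cycles give at most $\Delta_1$ further sets.

For the remaining sets, walk away from $x$. If $M'$ has an atom of the required colour at the current vertex, the walk must follow it, because no candidate uses that port. Otherwise the next atom is a candidate, and there are at most $\Delta_1$ choices for its edge.

Choosing the second colour costs an extra factor of at most $\Delta+\ell\le2\Delta$. Indeed, the first atom after $x$ is either one of at most $\Delta$ atoms of $M'$, or one of $\ell$ candidates on its chosen edge.

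On a cycle, the last candidate is determined by following $M'$ backwards from $x$. Thus, for $k\ge3$, at most $2\Delta\Delta_1^{k-2}$ cycles through $x$ have $k$ candidates. For a path, choose the position of $x$ among its candidates and walk in both directions. This gives $O(\Delta\Delta_1^{199})$ bad sets of the third kind.

Now let every defective edge choose one of its candidates uniformly and independently. A bad set $F$ is chosen with probability $\ell^{-|F|}$. Put $x_F=(2/\ell)^{|F|}$. For every defective edge $e$,
$$
\begin{aligned}
\sum_{F\text{ using }e}x_F
&\le\ell\Big[3\Delta_1\Big(\frac2\ell\Big)^2+\sum_{k\ge3}2\Delta\Delta_1^{k-2}\Big(\frac2\ell\Big)^k+O(\Delta\Delta_1^{199})\Big(\frac2\ell\Big)^{200}\Big]\\
&=O\Big(\frac{\Delta_1}{\ell}+\frac{\Delta\Delta_1}{\ell^2}+\Delta\Big(\frac{\Delta_1}{\ell}\Big)^{199}\Big)=O(\Delta^{-0.004})\le\frac12.
\end{aligned}
$$
It follows that
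$$x_F\prod_{F'\sim F}(1-x_{F'})\ge x_F\,2^{-|F|}=\ell^{-|F|}.$$
By the local lemma, some choice contains no bad set.

Together with $M'$, this choice is a proper colouring of all edges from their lists, with no two-coloured cycle. Every two-coloured path contains at most $199$ candidates, so it has at most $199+200(L-1)<200L$ edges. This proves Theorem 1. ∎
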